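\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}{Question}

\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\ps}[1]{(\!(#1)\!)}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Hr}{\mathrm{H}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Br}{\operatorname{Br}}
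\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\res}{\operatorname{res}}

\title{Milnor $K$-groups of finite extensions of $p$-special fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a field all of whose finite extensions have degree a power of a prime $p$, and let $L/F$ be an extension of degree $n>1$. When $n=p$, a lemma of Bass and Tate says that $\K_2(L)$ is generated by the symbols with one entry in $F$. This fails from $n=p^2$ on. We prove that, in every degree and every characteristic, the quotient of $\K_2(L)$ by these symbols is killed by $n/p$. The proof is a computation of intersection numbers modulo $p$, in which the projective space $L^\times/F^\times$ behaves like an algebra of divided powers. It follows that the Milnor ring of $L$ is generated over that of $F$ in degrees at most one, up to torsion of explicitly bounded exponent. Applications to Brauer groups and to the Galois cohomology of tori are also given.
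\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:Intro}

\subsection{Context of the problem}

Let $L/F$ be a finite extension of fields. The Milnor ring $\K_*(L)$ is a graded module over $\K_*(F)$, and one would like to know how far this module is from being generated in degrees at most one. The first group to understand is
\[
    Q(L/F)=\K_2(L)\big/\K_1(F)\cdot\K_1(L),
\]
the quotient of $\K_2(L)$ by the subgroup generated by the symbols $\{c,w\}$ with $c\in F^\times$ and $w\in L^\times$. Such symbols are much easier to handle than arbitrary ones. Their norms are given by the projection formula, and they become divisible when roots of elements of $F$ are extracted.

Fix a prime $p$. The field $F$ is called \emph{$p$-special} if the degree of each of its finite extensions is a power of $p$. Many questions in $K$-theory and Galois cohomology reduce to such fields by a transfer argument. Bass and Tate \cite[Chapter I, \S5]{BassTate} proved that $Q(L/F)=0$ when $F$ is $p$-special and $[L:F]=p$. Their lemma is used both in the construction of norm maps in Milnor $K$-theory and in the proof of the Merkurjev--Suslin theorem (see \cite[Chapters 7 and 8]{GS}).

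For $[L:F]=p^r$, applying the lemma along a tower shows that $\K_*(L)$ is generated over $\K_*(F)$ in degrees at most $r$. Becher \cite{Becher} obtained a logarithmic bound of this kind over arbitrary fields. Positselski \cite{PosDivisible} studied the relations between the generators, and showed that they are quadratic in the situation of Bass and Tate. These results give no information on $Q(L/F)$ when $r\ge2$, and this group can then be non-zero (Example \ref{ex:LowerBound}). To our knowledge, it was not known whether it is always a torsion group. The usual argument with norms does not decide this: when $L/F$ is Galois, it only controls the elements of $\K_2(L)$ fixed by the Galois group.

The problem is related to the structure of absolute Galois groups. Bogomolov's freeness conjecture \cite{Bogomolov}, as extended by Positselski \cite{PosKoszul}, predicts that a symbol over $L$ becomes divisible by $p$ once enough roots of elements of $F$ are adjoined. It predicts neither a relation in $\K_2(L)$ itself nor a bound on the order of the roots. A bound on the exponent of $Q(L/F)$ provides both, and the purpose of this article is to prove such a bound.

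\subsection{Statement of the main results}

Our first result extends the lemma of Bass and Tate, which is the case $r=1$, to all degrees.

\begin{mainthm}[Theorem \ref{thm:K2}]\label{main:K2}
Let $F$ be a $p$-special field and $L/F$ an extension of degree $p^r$, with $r\ge1$. Then
\[
    p^{r-1}\,\K_2(L)\subseteq\K_1(F)\cdot\K_1(L).
\]
\end{mainthm}

The inclusion holds integrally. There is no assumption on the characteristic, on separability or on roots of unity. For an arbitrary base field, one gets the same relations after an extension of degree prime to $p$ (Corollary \ref{cor:AnyField}). In higher degrees we obtain a bound that is uniform over the whole Milnor ring.

\begin{mainthm}[Theorem \ref{thm:Km}]\label{main:Km}
Let $F$ be a $p$-special field and $L/F$ an extension of degree $p^r$. Then
\[
    p^{r(r-1)/2}\,\K_m(L)\subseteq\K_{m-1}(F)\cdot\K_1(L)\qquad\text{for all }m\ge1.
\]
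\end{mainthm}

With divisible coefficients the torsion disappears, and Galois cohomology is generated by cup products with classes from the base field.

\begin{mainthm}[Theorem \ref{thm:Cohomology}]\label{main:Cohomology}
Let $F$ be a $p$-special field of characteristic different from $p$.
\begin{enumerate}[\upshape(i)]
    \item For every algebraic extension $L/F$ and every $m\ge1$, the cup product
    \[
        \K_{m-1}(F)\otimes\Hr^1(L,\Qbb_p/\Zbb_p(1))\to\Hr^m(L,\Qbb_p/\Zbb_p(m))
    \]
    is surjective.
    \item If $[L:F]=n>1$, every element of $\Br(L)[p]$ is split by adjoining to $L$ all the $n$-th roots of finitely many elements of $F$.
    \item Suppose that $F$ contains all roots of unity of $p$-power order. For every $F$-torus $T$, the image of the cup product $\Hr^2(F,\Zbb)\otimes T(F)\to\Hr^2(F,T)$ is the maximal divisible subgroup of $\Hr^2(F,T)$.
\end{enumerate}
\end{mainthm}

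No corestriction occurs in these statements. For comparison, De Clercq \cite{DeClercq} has recently identified, for finite coefficients, the sums of \emph{corestrictions} of cup products with Kummer classes: they are the $R$-trivial classes.

Two points are left open. The exponent in Theorem \ref{main:K2} is optimal for $r\le2$, but for larger $r$ we only show that the optimal exponent lies between $p^{\lfloor r/2\rfloor}$ and $p^{r-1}$. Moreover, we do not know whether $Q(L/F)$ is a torsion group for an arbitrary field $F$.

Let us describe the proof of Theorem \ref{main:K2}. We regard $L^\times/F^\times$ both as a group and as the set of rational points of a projective space $\Pbb(L)$, a point of view familiar from the work of Bogomolov and Tschinkel \cite{BogomolovTschinkel}. We construct algebraic families of pairs $(y,u)$ whose symbols are killed by $p^k$ in $Q(L/F)$, and we record their multidegrees modulo $p$. The aim is to reach a family that covers $\Pbb(L)\times\Pbb(L)$ with degree prime to $p$. The use of such degrees to find points over $p$-special fields is classical, see \cite[Chapter 4]{Pfister} and \cite[Chapter 13]{Fulton}; it is also basic to Rost's chain lemma \cite{HW}.

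In this language, Bass and Tate take for $u$ a product of $j$ linear polynomials in $y$. The resulting family has degree $j!$ over a fixed $y$, so their construction stops at $j=p-1$. The new step is to replace $y$ by a $p$-th power. This costs a factor $p$ in the exponent, but it kills the Chern class of $y$ modulo $p$. After exchanging the roles of $y$ and $u$, the construction can then be continued through one more digit of $j$ in base $p$.

Paragraphs \ref{subsec:Notation} and \ref{subsec:Cycles} fix the notation and collect the facts from intersection theory that we need. Theorem \ref{main:K2} is proved in section \ref{sec:Families}. Section \ref{sec:Applications} contains the proofs of Theorems \ref{main:Km} and \ref{main:Cohomology}, followed by examples and questions.

\subsection{Notations and conventions}\label{subsec:Notation}

\emph{Milnor $K$-groups.} For a field $E$, the ring $\K_*(E)$ is the quotient of the tensor algebra of $E^\times$ by the Steinberg relations $\{a,1-a\}=0$, $a\ne0,1$. It is graded commutative, and $\{a,a\}=\{-1,a\}$. For an extension $L/F$, we write $\K_i(F)\cdot\K_j(L)$ for the subgroup of $\K_{i+j}(L)$ generated by the products.

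\emph{Special fields.} Throughout, $F$ is a $p$-special field. Its finite extensions are again $p$-special. Every finite extension of $F$ is a tower of extensions of degree $p$. For the separable part, this holds because the absolute Galois group of $F$ is a pro-$p$ group. The inseparable part is trivial unless $F$ has characteristic $p$, in which case the assertion is clear.

\emph{Cycles.} For a projective $F$-scheme $W$, we denote by $\CH(W)$ its total Chow group. The \emph{degree} $\deg z\in\Fbb_p$ of a class $z\in\CH(W)$ is the degree over $F$ of its zero-dimensional component, reduced modulo $p$. A closed point of $W$ is either rational or of degree divisible by $p$. Therefore
\begin{equation}\label{eq:Point}
    \deg z\ne0\quad\Longrightarrow\quad W(F)\ne\varnothing.
\end{equation}
We use freely the projection formula and the equality $\deg(z\times z')=\deg z\cdot\deg z'$.

\emph{Binomial coefficients.} Let $q$ be a power of $p$, possibly $q=1$. Lucas' theorem gives the following congruences modulo $p$, for $i\ge0$:
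\begin{equation}\label{eq:Lucas}
    \binom{i+q-1}{q-1}\equiv
    \begin{cases}1&\text{if }q\mid i,\\0&\text{otherwise,}\end{cases}
    \qquad\qquad
    \binom{iq+q-1}{q}\equiv i.
\end{equation}

\subsection{Dependence loci}\label{subsec:Cycles}

Let $L/F$ be an extension of degree $n$, and let $W$ be a projective $F$-scheme. An \emph{$L$-section} on $W$ consists of a line bundle $\Lcal$ and an element $y\in\Hr^0(W,\Lcal)\otimes_FL$. Equivalently, it is a morphism $\Lcal^{-1}\to\Ocal_W\otimes_FL$. We denote it simply by $y$, and we put $h_y=c_1(\Lcal)$. At a point $w\in W(F)$, it has a value $y(w)\in L$, well defined up to multiplication by $F^\times$.

An element $a\in L$ defines a constant $L$-section, with $h_a=0$. The multiplication of $L$ and the tensor product of line bundles define the product $yy'$ of two $L$-sections. Its values are the products of the values, and $h_{yy'}=h_y+h_{y'}$. We keep the same name for an $L$-section and for its pullbacks. The space $\Pbb(L)\cong\Pbb^{n-1}_F$ of $F$-lines in $L$ carries a \emph{tautological} $L$-section, given by the inclusion $\Ocal(-1)\subseteq\Ocal\otimes_FL$. Its values are non-zero, and its Chern class is that of a hyperplane.

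Let $y_1,\dots,y_d$ be $L$-sections on $W$, with line bundles $\Lcal_1,\dots,\Lcal_d$. Their \emph{dependence locus} is the reduced closed subscheme of $W$ on which the morphism
\[
    \Ecal:=\Lcal_1^{-1}\oplus\dots\oplus\Lcal_d^{-1}\to\Ocal_W\otimes_FL
\]
has rank less than $d$. A rational point $w$ belongs to it if and only if $y_1(w),\dots,y_d(w)$ are linearly dependent over $F$. Let $H_e$ denote the sum of all monomials of degree $e$ in the given variables. The next lemma is a special case of the Thom--Porteous formula.

\begin{lm}\label{lm:Dependence}
Let $\iota:D\hookrightarrow W$ be the dependence locus of $y_1,\dots,y_d$, where $1\le d\le n+1$. For every $z\in\CH(W)$, there exists $z'\in\CH(D)$ such that
\[
    \iota_*z'=H_{n+1-d}(h_{y_1},\dots,h_{y_d})\cap z.
\]
\end{lm}

\begin{proof}
Let $\pi:P\to W$ be the bundle of lines in $\Ecal$. After a basis of $L$ is chosen, the composite $\Ocal_P(-1)\to\pi^*\Ecal\to\Ocal_P\otimes_FL$ is given by $n$ sections of $\Ocal_P(1)$. Their common zero locus $Z$ satisfies $\pi(Z)\subseteq D$. Intersecting successively with the corresponding pseudo-divisors \cite[\S2.3]{Fulton}, we represent $c_1(\Ocal_P(1))^n\cap\pi^*z$ by a cycle supported on $Z$. Let $z'$ be its pushforward to $D$. By the definition of Segre classes \cite[\S3.1]{Fulton}, we have $\iota_*z'=s_{n+1-d}(\Ecal)\cap z$. It remains to note that $s(\Ecal)=c(\Ecal)^{-1}=\prod_i(1-h_{y_i})^{-1}$.
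\end{proof}

\begin{cor}\label{cor:Nilpotent}
Let $y$ be an $L$-section on $W$ such that $y(w)\ne0$ for all $w\in W(F)$. Then $\deg(h_y^n\cap z)=0$ for every $z\in\CH(W)$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lm:Dependence} with $d=1$. The locus $D$ has no rational point, so $\deg z'=0$ by \eqref{eq:Point}.
\end{proof}

\section{Families of symbols}\label{sec:Families}

In this section, $L/F$ is an extension of degree $n=p^r$ with $r\ge1$. We prove the following statement.

\begin{thm}[Theorem \ref{main:K2}]\label{thm:K2}
The group $Q(L/F)$ is killed by $p^{r-1}$.
\end{thm}

\subsection{Preliminary remarks}

For $a,b\in L^\times$, let $\pair{a,b}$ be the class of $\{a,b\}$ in $Q(L/F)$. These classes generate $Q(L/F)$. The pairing $\pair{-,-}$ is bimultiplicative and antisymmetric, and it only depends on the classes of $a$ and $b$ in $L^\times/F^\times$.

\begin{lm}\label{lm:Line}
If $a,b\in L^\times$ and $1,a,b$ are linearly dependent over $F$, then $\pair{a,b}=0$.
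\end{lm}

\begin{proof}
We may assume that $a,b\notin F$, so that $b=\alpha a+\beta$ with $\alpha\in F^\times$ and $\beta\in F$. If $\beta=0$, then $\pair{a,b}=\pair{a,a}=\pair{-1,a}=0$. Otherwise, $\pair{a,b}=\pair{-\alpha a/\beta,\,1+\alpha a/\beta}=0$.
\end{proof}

The mechanism of the proof can be seen in the first new case, which we treat by hand. It will not be used later.

\begin{ex}\label{ex:Quartic}
Let $p=2$ and $n=4$, and let $a,b\in L^\times$. We show that $2\pair{a,b}=0$. We may assume that $a^2\notin F$. For $(\lambda,\mu)\in F^2\setminus\{0\}$, put $u=b(\lambda a^2+\mu)\in L^\times$. Lemma \ref{lm:Line} gives $\pair{a^2,\lambda a^2+\mu}=0$, whence $2\pair{a,b}=2\pair{a,u}$.

The determinant of $(1,u,a,au^2)$ in a basis of $L$ is a binary cubic form in $(\lambda,\mu)$. As $F$ is $2$-special, it has a non-trivial zero. For the corresponding $u$, there is a non-trivial relation
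\[
    \alpha+\beta u=a(\gamma+\delta u^2),\qquad\alpha,\beta,\gamma,\delta\in F.
\]
If both sides vanish, then $u^2\in F$ and $2\pair{a,u}=0$. Otherwise, by Lemma \ref{lm:Line},
\[
    2\pair{a,u}=2\pair{\alpha+\beta u,u}-\pair{\gamma+\delta u^2,u^2}=0.
\]
\end{ex}

We return to the general case. Let $k\ge0$. A \emph{family of level $k$} is a quadruple $(W,z,y,u)$, where $W$ is a projective $F$-scheme, $z\in\CH(W)$, and $y,u$ are $L$-sections on $W$ such that
\[
    y(w)\ne0,\qquad u(w)\ne0,\qquad p^k\pair{y(w),u(w)}=0\qquad\text{for all }w\in W(F).
\]
No condition is imposed at the other points of $W$. The \emph{multidegrees} of the family are the elements
\[
    d_{i,j}=\deg(h_y^ih_u^j\cap z)\in\Fbb_p,\qquad i,j\ge0.
\]
By Corollary \ref{cor:Nilpotent},
\begin{equation}\label{eq:Truncation}
    d_{i,j}=0\qquad\text{if }i\ge n\text{ or }j\ge n.
\end{equation}

Consider the ring $R=\Fbb_p[s,t]/(s^n,t^n)$, which is the Chow ring of $\Pbb(L)\times\Pbb(L)$ modulo $p$. Put
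\[
    S_i=s^{n-1-i},\qquad T_i=t^{n-1-i}\qquad(0\le i<n),
\]
and $S_i=T_i=0$ for $i\ge n$. Thus $S_iT_j$ is the class of a product of linear subspaces of dimensions $i$ and $j$, and $S_{n-1}=T_{n-1}=1$. The \emph{class} of a family is
\[
    \sum_{0\le i,j<n}d_{i,j}\,S_iT_j\in R.
\]
Let $I_k\subseteq R$ be the set of classes of families of level $k$. Clearly $I_k\subseteq I_{k+1}$. Exchanging $y$ and $u$, we see that $I_k$ is stable under the exchange of $s$ and $t$.

\begin{prop}\label{prop:Criterion}
If $I_k$ contains an element with non-zero constant term, then $Q(L/F)$ is killed by $p^k$.
\end{prop}

\begin{proof}
By assumption, there is a family $(W,z,y,u)$ of level $k$ with $d_{n-1,n-1}\ne0$. Let $a,b\in L^\times$. Let $W_1\subseteq W$ be the dependence locus of $y$ and $a$, and let $W_2\subseteq W_1$ be the dependence locus of $u$ and $b$. Since $H_{n-1}(h,0)=h^{n-1}$, two applications of Lemma \ref{lm:Dependence} show that $h_y^{n-1}h_u^{n-1}\cap z$ comes from $\CH(W_2)$. This class has non-zero degree, so $W_2$ has a rational point $w$ by \eqref{eq:Point}. The values $y(w)$ and $u(w)$ are non-zero, hence lie in $F^\times a$ and $F^\times b$ respectively. It follows that $p^k\pair{a,b}=0$.
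\end{proof}

\subsection{Operations on families}

We begin with two families of level $0$.

\begin{lm}\label{lm:Basic}
The set $I_0$ contains $T_0$ and
\[
    \sigma:=\sum_{j=1}^{n-1}S_{n-j}T_j.
\]
\end{lm}

\begin{proof}
For the first class, take $W=\Pbb(L)$ with its fundamental class, let $y$ be tautological, and let $u=1$. The only non-zero multidegree is $d_{n-1,0}=1$.

For the second, let $y$ and $u$ be the two tautological $L$-sections on $\Pbb(L)\times\Pbb(L)$, and let $W$ be the dependence locus of $1,y,u$. By Lemma \ref{lm:Dependence}, there exists $z\in\CH(W)$ whose pushforward to $\Pbb(L)\times\Pbb(L)$ is $H_{n-2}(0,h_y,h_u)$. By Lemma \ref{lm:Line}, $(W,z,y,u)$ is a family of level $0$. For $0\le i,j<n$, its multidegree $d_{i,j}$ is $1$ if $i+j=n$ and $0$ otherwise.
\end{proof}

The ring $R$ is a free module over $\Fbb_p[s]/(s^n)$ with basis $T_0,\dots,T_{n-1}$. Let $*_t$ be the $\Fbb_p[s]/(s^n)$-bilinear product on $R$ defined by
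\[
    T_i*_tT_j=\binom{i+j}{i}T_{i+j}.
\]
Symmetrically, let $*_s$ be the $\Fbb_p[t]/(t^n)$-bilinear product defined by $S_i*_sS_j=\binom{i+j}{i}S_{i+j}$. These two products reflect the multiplicativity of $\pair{-,-}$ in each variable.

\begin{prop}\label{prop:Product}
Each set $I_k$ is stable under $*_t$ and under $*_s$.
\end{prop}

\begin{proof}
By symmetry, it is enough to treat $*_t$. Let $(W,z,y,u)$ and $(W',z',y',u')$ be families of level $k$, with multidegrees $d_{i,j}$ and $d'_{i,j}$. Let $W''\subseteq W\times_FW'$ be the dependence locus of $y$ and $y'$. By Lemma \ref{lm:Dependence}, we may choose $z''\in\CH(W'')$ with pushforward $H_{n-1}(h_y,h_{y'})\cap(z\times z')$.

At a rational point $(w,w')$ of $W''$, we have $y'(w')\in F^\times y(w)$. Moreover $u(w)u'(w')\ne0$, because $L$ is a field, and
\[
    p^k\pair{y(w),u(w)u'(w')}=p^k\pair{y(w),u(w)}+p^k\pair{y'(w'),u'(w')}=0.
\]
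Hence $(W'',z'',y,uu')$ is a family of level $k$. Expanding $h_y^i(h_u+h_{u'})^jH_{n-1}(h_y,h_{y'})$, we find that its multidegrees are
\begin{equation}\label{eq:Multidegrees}
    d''_{i,j}=\sum_{l=0}^{j}\binom{j}{l}\sum_{e=0}^{n-1}d_{i+n-1-e,\,l}\;d'_{e,\,j-l}.
\end{equation}

Write the classes of the three families as $\sum_jA_jT_j$, $\sum_jA'_jT_j$ and $\sum_jA''_jT_j$, where $A_j=\sum_id_{i,j}S_i$, and similarly for $A'_j$ and $A''_j$. For $0\le i,j<n$, the coefficient of $S_i=s^{n-1-i}$ in the ordinary product $A_lA'_{j-l}$ is the sum of the terms $d_{e',l}\,d'_{e,j-l}$ with $0\le e,e'<n$ and $e+e'=i+n-1$. By \eqref{eq:Truncation}, this is the inner sum in \eqref{eq:Multidegrees}. Therefore $A''_j=\sum_l\binom jlA_lA'_{j-l}$. In other words, the third class is the $*_t$-product of the first two.
\end{proof}

The last operation is the only one that changes the level.

\begin{prop}\label{prop:Power}
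If $f(s,t)\in I_k$, then $f(0,t)\in I_{k+1}$.
\end{prop}

\begin{proof}
Let $(W,z,y,u)$ be a family of level $k$, with class $f$ and multidegrees $d_{i,j}$. Let $x$ be the tautological $L$-section on $\Pbb(L)$, and let $W'\subseteq\Pbb(L)\times_FW$ be the dependence locus of $x^p$ and $y$. By Lemma \ref{lm:Dependence}, we may choose $z'\in\CH(W')$ with pushforward $H_{n-1}(p\,h_x,h_y)\cap([\Pbb(L)]\times z)$.

At a rational point $(v,w)$ of $W'$, we have $x(v)^p\in F^\times y(w)$, so that
\[
    p^{k+1}\pair{x(v),u(w)}=p^k\pair{y(w),u(w)}=0.
\]
Hence $(W',z',x,u)$ is a family of level $k+1$. Since $H_{n-1}(p\,h_x,h_y)\equiv h_y^{n-1}$ modulo $p$, its multidegrees are
\[
    d'_{i,j}=\deg(h_x^i\cap[\Pbb(L)])\cdot d_{n-1,j}.
\]
The first factor is $1$ for $i=n-1$ and $0$ otherwise. The class of this family is thus $\sum_jd_{n-1,j}T_j=f(0,t)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main:K2}}

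What remains is a computation in $R$.

\begin{prop}\label{prop:Step}
Let $0\le k\le r-1$ and $q=p^k$. If $T_{q-1}\in I_k$, then there exists $f\in I_k$ such that $f(0,t)=T_{pq-1}$.
\end{prop}

\begin{proof}
By symmetry, $S_{q-1}\in I_k$. By Lemma \ref{lm:Basic} and Proposition \ref{prop:Product}, the set $I_k$ contains
\[
    \tau:=\sigma*_sS_{q-1}=\sum_{j=1}^{n-1}\binom{n-j+q-1}{q-1}S_{n-j+q-1}\,T_j.
\]
As $q$ divides $n$, the first congruence in \eqref{eq:Lucas} shows that only the multiples $j=iq$ of $q$ contribute, each with coefficient $1$. Thus
\[
    \tau=\sum_{i=1}^{n/q-1}s^{(i-1)q}\,T_{iq}.
\]
Since $n/q\ge2$, we obtain $\tau(0,t)=T_q$.

Define $f_1=T_{q-1}$ and $f_{i+1}=f_i*_t\tau$ for $1\le i<p$. All these elements belong to $I_k$, by Proposition \ref{prop:Product}. The substitution $s=0$ commutes with $*_t$, and the second congruence in \eqref{eq:Lucas} gives
\[
    T_{iq-1}*_tT_q=i\,T_{(i+1)q-1}.
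\]
By induction, $f_i(0,t)=(i-1)!\,T_{iq-1}$. In particular $f_p(0,t)=-T_{pq-1}$, by Wilson's theorem. Replacing $z$ by $-z$ in a family changes the sign of its class, so $f=-f_p$ belongs to $I_k$ and has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K2}]
We claim that $T_{p^k-1}\in I_k$ for $0\le k\le r-1$. For $k=0$, this is part of Lemma \ref{lm:Basic}. If it holds for some $k<r-1$, then Propositions \ref{prop:Step} and \ref{prop:Power} show that it holds for $k+1$. This proves the claim.

Now apply Proposition \ref{prop:Step} once more, with $k=r-1$. We obtain $f\in I_{r-1}$ such that $f(0,t)=T_{n-1}=1$. The theorem follows from Proposition \ref{prop:Criterion}.
\end{proof}

\begin{cor}\label{cor:AnyField}
Let $M/E$ be a separable extension of arbitrary fields, of degree less than $p^{r+1}$ with $r\ge1$, and let $a,b\in M^\times$. There exist a finite extension $E'/E$ of degree prime to $p$ and finitely many elements $c_i\in E'^\times$, $w_i\in(M\otimes_EE')^\times$ such that
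\[
    p^{r-1}\{a,b\}=\sum_i\{c_i,w_i\}
\]
in $\K_2$ of every field factor of $M\otimes_EE'$.
\end{cor}

\begin{proof}
Let $F/E$ be an algebraic extension such that $F$ is $p$-special and all finite subextensions have degree prime to $p$ \cite[\S101]{EKM}. The algebra $M\otimes_EF$ is a product of fields $L_j$ of degree at most $p^r$ over $F$. Theorem \ref{thm:K2} gives a relation of the required form in each $\K_2(L_j)$, the case $L_j=F$ being trivial. Extend the elements of $L_j^\times$ that occur by $1$ on the other factors, and collect all the terms. The resulting relations hold over a finite subextension $E'$ of $F/E$, since $\K_2$ commutes with filtered unions of fields.
\end{proof}

\section{Higher $K$-groups and Galois cohomology}\label{sec:Applications}

We now deduce Theorems \ref{main:Km} and \ref{main:Cohomology}, and then compare our bounds with examples.

\subsection{Higher Milnor $K$-groups}

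For $r\ge0$ and $m\ge1$, put
\[
    e(r,m)=\sum_{j=1}^{m-1}\max(r-j,0)\le\frac{r(r-1)}2.
\]

\begin{thm}[Theorem \ref{main:Km}]\label{thm:Km}
Let $L/F$ be an extension of degree $p^r$. For all $m\ge1$, we have
\[
    p^{e(r,m)}\,\K_m(L)\subseteq\K_{m-1}(F)\cdot\K_1(L).
\]
\end{thm}

\begin{proof}
The assertion is trivial if $r=0$ or $m=1$. Let $r\ge1$ and $m\ge2$, and argue by induction on $r$. Choose an intermediate field $L'$ with $[L:L']=p$. By the Bass--Tate lemma, that is, Theorem \ref{thm:K2} for $L/L'$, we have $\K_2(L)=\K_1(L')\cdot\K_1(L)$. Applying this repeatedly gives $\K_m(L)=\K_{m-1}(L')\cdot\K_1(L)$. The induction hypothesis then yields
\[
    p^{e(r-1,m-1)}\,\K_m(L)\subseteq\K_{m-2}(F)\cdot\K_1(L')\cdot\K_1(L)\subseteq\K_{m-2}(F)\cdot\K_2(L).
\]
By Theorem \ref{thm:K2}, multiplication by $p^{r-1}$ sends the last group into $\K_{m-1}(F)\cdot\K_1(L)$. Finally, $e(r-1,m-1)+r-1=e(r,m)$.
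\end{proof}

\subsection{Brauer groups and tori}

We use two forms of the norm residue isomorphism theorem. Let $E$ be a field of characteristic different from $p$. By the theorem of Rost and Voevodsky \cite{Voevodsky,HW}, the Galois symbol is an isomorphism
\begin{equation}\label{eq:NormResidue}
    \K_m(E)\otimes\Qbb_p/\Zbb_p\xrightarrow{\ \sim\ }\Hr^m(E,\Qbb_p/\Zbb_p(m)).
\end{equation}

Next, let $N$ be a power of $p$, and suppose that $E$ contains a primitive $N$-th root of unity $\zeta$. Kummer theory attaches to $a\in E^\times$ a character $\chi_{a,N}\in\Hr^1(E,\Qbb/\Zbb)=\Hr^2(E,\Zbb)$, which is zero if $a$ is an $N$-th power. By the theorem of Merkurjev and Suslin \cite{MS}, the homomorphism
\[
    \beta_N:\K_2(E)\to\Br(E)[N],\qquad\{a,b\}\mapsto\chi_{a,N}\cup b,
\]
is surjective. If $N'$ divides $N$ and $\chi_{a,N'}$ is defined using $\zeta^{N/N'}$, then $\chi_{a,N'}=(N/N')\chi_{a,N}$. Consequently
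\begin{equation}\label{eq:Compatibility}
    \beta_{N'}=(N/N')\,\beta_N.
\end{equation}
Roots of unity will always be chosen in this compatible way.

\begin{thm}[Theorem \ref{main:Cohomology}]\label{thm:Cohomology}
Suppose that the characteristic of $F$ is different from $p$.
\begin{enumerate}[\upshape(i)]
    \item For $L/F$ algebraic and $m\ge1$, the group $\Hr^m(L,\Qbb_p/\Zbb_p(m))$ is generated by the cup products of elements of $\K_{m-1}(F)$ with elements of $\Hr^1(L,\Qbb_p/\Zbb_p(1))$.
    \item If $[L:F]=n>1$, every element of $\Br(L)[p]$ is split by adjoining to $L$ all the $n$-th roots of finitely many elements of $F$.
    \item Suppose that $F$ contains all roots of unity of $p$-power order. Let $T$ be an $F$-torus split by an extension of degree $n$. Then the image of
    \[
        \Hr^2(F,\Zbb)\otimes T(F)\xrightarrow{\ \cup\ }\Hr^2(F,T)
    \]
    equals $n\Hr^2(F,T)$, and it is the maximal divisible subgroup of $\Hr^2(F,T)$.
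\end{enumerate}
\end{thm}

\begin{proof}
For (i), apply Theorem \ref{thm:Km} to the finite subextensions of $L/F$. It shows that the cokernel of $\K_{m-1}(F)\otimes\K_1(L)\to\K_m(L)$ is a torsion group. This map therefore becomes surjective after tensoring with $\Qbb_p/\Zbb_p$, and we conclude by \eqref{eq:NormResidue}.

For (ii), note that $F$ contains $\mu_p$, since $[F(\mu_p):F]<p$. An element of $\Br(L)[p]$ thus has the form $\beta_p(x)$ with $x\in\K_2(L)$. By Theorem \ref{thm:K2}, we can write $(n/p)x=\sum_i\{c_i,w_i\}$ with $c_i\in F^\times$ and $w_i\in L^\times$. Let $E$ be obtained by adjoining to $L$ the $n$-th roots of $1$ and of the $c_i$. By \eqref{eq:Compatibility}, the image of $\beta_p(x)$ in $\Br(E)$ is
\[
    \beta_n\big((n/p)x\big)=\sum_i\chi_{c_i,n}\cup w_i=0.
\]

For (iii), let $L/F$ be a splitting field of $T$ of degree $n$. The group $\Br(L)$ is $p$-primary, so each of its elements has the form $\beta_N(x)$ for some power $N$ of $p$. We have $nx=\sum_i\{c_i,w_i\}$ with $c_i\in F^\times$; this is trivial if $n=1$ and follows from Theorem \ref{thm:K2} otherwise. By \eqref{eq:Compatibility},
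\[
    \beta_N(x)=\beta_{nN}(nx)=\sum_i\chi_{c_i,nN}\cup w_i,
\]
and the characters $\chi_{c_i,nN}$ are defined over $F$. As $T$ is split over $L$, it follows that $\Hr^2(L,T)$ is generated by the classes $\res_{L/F}(\chi)\cup g$ with $\chi\in\Hr^2(F,\Zbb)$ and $g\in T(L)$. The corestriction of such a class is $\chi\cup N_{L/F}(g)$. Hence the image $C$ of the cup product in (iii) satisfies
\[
    n\Hr^2(F,T)\subseteq\cores_{L/F}\Hr^2(L,T)\subseteq C.
\]
On the other hand, $\Hr^2(F,\Zbb)\cong F^\times\otimes\Qbb_p/\Zbb_p$ by Kummer theory, so $C$ is divisible. Every divisible subgroup of $\Hr^2(F,T)$ is contained in $n\Hr^2(F,T)$, and both assertions follow.
\end{proof}

\begin{rmk}
Forgetting the bound in (ii) gives back the qualitative statement mentioned in the introduction. Let $F_\infty$ be generated over $F$ by all $p$-power roots of elements of $F$. By (ii), $\Br(M)[p]=0$ for every finite extension $M$ of $F_\infty$. The absolute Galois group of $F_\infty$ is therefore a free pro-$p$ group \cite[I.4.2 and II.3.1]{Serre}, as Bogomolov's conjecture predicts for Sylow subgroups. Our argument does not apply to the versions of that conjecture in which the base field is not $p$-special.
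\end{rmk}

\subsection{Examples}

The exponents in Theorems \ref{thm:K2} and \ref{thm:Km} cannot be bounded independently of the degree.

\begin{ex}\label{ex:LowerBound}
Let $m\ge2$. Let $F$ be obtained from $\Cbb\ps{t_1}\cdots\ps{t_m}$ by adjoining all roots of the $t_i$ of order prime to $p$. Its absolute Galois group is $\Zbb_p^m$, so it is $p$-special. Its natural valuation $v$ is henselian, with value group $\Zbb_{(p)}^m$. Choose integers $r_1\ge\dots\ge r_m\ge0$ with sum $r$ and with $r_1=\lceil r/m\rceil$, and put
\[
    L=F\big(t_1^{1/p^{r_1}},\dots,t_m^{1/p^{r_m}}\big).
\]
Then $[L:F]=p^r$ and $v(L^\times)=\bigoplus_ip^{-r_i}\Zbb_{(p)}$. For $a\ne0,1$, the vectors $v(a)$ and $v(1-a)$ are equal unless one of them is zero. Hence there is a homomorphism
\[
    \K_m(L)\to\Qbb,\qquad\{a_1,\dots,a_m\}\mapsto\det\big(v(a_1),\dots,v(a_m)\big).
\]
It sends $\K_{m-1}(F)\cdot\K_1(L)$ into $p^{-r_1}\Zbb_{(p)}$, and it sends the symbol formed by the $t_i^{1/p^{r_i}}$ to $p^{-r}$. The exponent of $\K_m(L)/\K_{m-1}(F)\cdot\K_1(L)$ is therefore at least $p^{r-\lceil r/m\rceil}$.

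For $m=2$, the group $Q(L/F)$ has exponent at least $p^{\lfloor r/2\rfloor}$. In particular, Theorem \ref{thm:K2} is optimal for $r=2$.
\end{ex}

The upper and lower bounds first differ in degree $p^3$.

\begin{question}
Let $F$ be $p$-special and $[L:F]=p^r$. Is $Q(L/F)$ always killed by $p^{\lfloor r/2\rfloor}$?
\end{question}

Apart from the fact that $n$ is a power of $p$, the hypothesis on $F$ enters the proof of Theorem \ref{thm:K2} only through \eqref{eq:Point}. In Example \ref{ex:Quartic}, it only serves to solve one cubic equation.

\begin{question}
Is $Q(M/E)$ a torsion group for every finite extension $M/E$ of arbitrary fields?
\end{question}

\end{document}
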